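\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\G{{\mathbb G}}
\def\W{{\mathbb W}}
\def\E{{\mathbb E}\,}
\def\HH{{\mathcal H}}
\def\EE{{\mathcal E}}
\def\LL{{\mathcal L}}
\def\ZZ{{\mathcal Z}}
\def\e{{\mathbf e}}
\def\d{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\LIM}{LIM}

\title{Fractional Brownian motion in a Weyl chamber:\\ fluctuations, limit shape and crystallization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$ independent fractional Brownian motions conditioned never to collide. For Hurst parameter $H=1/2$ their positions are the GUE eigenvalues. For every $H$ we determine the covariance matrix of the positions up to constants independent of $n$, and show that the semicircle law is replaced by a density proportional to $(R^2-x^2)^H$. The local structure has a phase transition at $H=1/2$: for $H<1/2$ the particles form a crystal.
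\end{abstract}

\section{Introduction and main results}

Let $B=(B_1,\ldots,B_n)$ consist of independent standard fractional Brownian motions (FBM) with Hurst parameter $H\in(0,1)$. Our subject is the behaviour of $B$ when it is conditioned not to leave the Weyl chamber
$$
\W:=\{x\in\R^n: x_1<\cdots<x_n\}.
$$

The theory of Brownian motion in cones is classical \cite{spitzer,deblassie,bs}. For FBM, Aurzada and Lifshits \cite{al} found the logarithmic tail of the exit time from parabola-shaped domains and pointed to cones as an open case. The half-line is now well understood: Molchan \cite{molchan} found the exponent, and M\"onch \cite{moench} (for $H<1/2$) and Hashorva and Novikov \cite{hn} found the exact asymptotics.

Among cones, $\W$ has a special place because it links exit problems with random matrices. Brownian motion conditioned to stay in $\W$ is Dyson's Brownian motion \cite{grabiner}. Its positions obey the semicircle law and converge locally to the sine process \cite{agz}, and a bulk particle has variance of order $\log n$ in units of the spacing \cite{gustavsson,dallaporta}. This picture rests on the Markov property and on determinants, and neither is available for $H\ne1/2$. The eigenvalues of a matrix FBM \cite{npa} are a different object: at a fixed time they form a classical Gaussian ensemble for every $H$. Here we describe the conditioned process for all $H$. We first have to define it.

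\begin{prop}\label{prop:ex}
As $\eps\to0$ and $T\to\infty$, the law of $B$ given $\{B(t)\in\W,\ \forall t\in[\eps,T]\}$ converges weakly in $C((0,\infty),\R^n)$. The limit $X$ is $H$-self-similar and stays in $\W$.
\end{prop}

Write $X_k:=X_k(1)$, and set $\nu:=H+1/2$, $\theta:=H/(1+H)$, $\hat k:=\min(k,n+1-k)$ and
$$
\Lambda_n:=n^{1/(2H+1)},\qquad \alpha_k:=\frac{\Lambda_n}{n}\Big(\frac n{\hat k}\Big)^{\theta},\qquad \gamma_k:=n^2\Big(\frac{\hat k}n\Big)^{1+\theta}.
$$
We will see that $\Lambda_n$ is the size of the system and $\alpha_k$ is the spacing near the $k$-th particle. Let $\LL_n$ be the symmetric matrix with $y\cdot\LL_ny=\sum_{k<n}\gamma_k(y_{k+1}-y_k)^2$. Unless stated otherwise, the constants $c,C$ and those implicit in $\asymp$ depend only on $H$. Our main estimate is the following.

\begin{thm}\label{thm:cov}
For all $n\ge4$ and $y\in\R^n$,
$$
\Var\sum_{k=1}^n y_kX_k\asymp y\cdot(I+\LL_n)^{-2H/(2H+1)}y .
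$$
In particular, $\Var X_k\asymp\alpha_k^2\,v_H(\hat k)$ for all $k$, and $\Var(X_{k+j}-X_k)\asymp\alpha_k^2\,v_H(j)$ for $1\le j\le\hat k/2$, where
$$
v_H(j):=\begin{cases}1,&H<1/2,\\ \log(1+j),&H=1/2,\\ j^{(2H-1)/(2H+1)},&H>1/2.\end{cases}
$$
\end{thm}

Thus the top particle fluctuates on the scale $n^{-H/((1+H)(1+2H))}$, which for $H=1/2$ is the Tracy--Widom scale $n^{-1/6}$. The next result extends the semicircle law.

\begin{thm}\label{thm:shape}
There is $R=R_H\in(0,\infty)$ such that, as $n\to\infty$,
$$
\E\max_{k\le n}\big|\Lambda_n^{-1}X_k-q_H(k/n)\big|\to0,
$$
where $q_H:[0,1]\to[-R,R]$ is the quantile function of the probability density proportional to $(R^2-x^2)_+^H$.
\end{thm}

Finally we look at the bulk on the scale of the spacing. Let $k=k(n)$ be such that $k/n$ converges to a point of $(0,1)$, and put
$$
\xi_j^{(n)}:=\frac{X_{k+j}-\E X_k}{\E(X_{k+1}-X_k)} .
$$

\begin{thm}\label{thm:crystal}
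{\rm(a)} Let $H<1/2$. The sequences $(\xi^{(n)}_j)_j$ are tight in $\R^\Z$. Every limit point has the form $(j+\zeta_j)_{j\in\Z}$, where $(\zeta_j)$ is stationary, centered and has exponential tails. The point process $\Xi:=\{j+\zeta_j: j\in\Z\}$ and its translate $\Xi+x$ have the same law if $x\in\Z$, and mutually singular laws otherwise. The variance of the number of points of $\Xi$ in an interval is bounded uniformly over all intervals.

{\rm(b)} Let $H>1/2$. For every $x\in\R$ the total variation distance between the laws of $(\xi_j^{(n)})_j$ and $(\xi_j^{(n)}+x)_j$ tends to zero, and $\Var(\xi^{(n)}_j-\xi^{(n)}_0)\asymp j^{(2H-1)/(2H+1)}$ for $1\le j\le\hat k/2$.
\end{thm}

So the sine process lies at the boundary between a solid and a liquid phase. Crystallization on the line is known for particles with long-range forces, such as the Coulomb gas \cite{kunz,jj}; see also \cite{agl,pei}. In our model the only interaction is the ban on collisions, and the order comes from the memory of the paths. That retarded interactions can produce order in one dimension has been argued in physics \cite{wla}. Related rigorous results concern non-crossing integer-valued surfaces of dimension at least two at low temperature \cite{agp}.

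As in \cite{al}, the scales result from a balance of small and large deviations. Per unit of logarithmic time, confining a particle to a corridor of width $\alpha$ costs $\alpha^{-1/H}$, and holding it at distance $n\alpha$ from the origin costs $(n\alpha)^2$. These are equal for $\alpha=\Lambda_n/n$. Such entropic repulsion heuristics go back to \cite{helfrich,fisher}. Theorem~\ref{thm:cov} says that the hard constraints act like springs of stiffness $\gamma_k$. In local units the displacements then resemble a field with spectral density $(|\omega_1|^{2H+1}+\omega_2^2)^{-1}$, which is integrable at zero exactly when $H<1/2$.

Section~\ref{sec:process} constructs $X$, and Section~\ref{sec:gaps} estimates the mean gaps. The lower and upper bounds of Theorem~\ref{thm:cov} are proved in Sections~\ref{sec:lower} and~\ref{sec:upper}. Sections~\ref{sec:shape} and~\ref{sec:crystal} contain the proofs of Theorems~\ref{thm:shape} and~\ref{thm:crystal}, and Section~\ref{sec:open} lists extensions and open questions.

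\section{The conditioned process}\label{sec:process}

\paragraph*{A periodic model.}
The process $e^{-Hs}B_1(e^s)$ is stationary, with the positive and exponentially decaying covariance $r(s)=\cosh(Hs)-\frac12|2\sinh(s/2)|^{2H}$. A beta integral gives its Fourier transform
$$
S(\omega)=\frac{c_H}{\pi}\cosh(\pi\omega)\,\Gamma(i\omega-H)\Gamma(-i\omega-H),\qquad c_H:=\Gamma(2H+1)\sin(\pi H).
$$
By Stirling's formula in a strip and Cauchy's estimates,
\begin{equation}\label{eq:S}
S(\omega)\asymp(1+|\omega|)^{-2\nu},\qquad |S'|+|S''|\le CS,\qquad S(\omega)=\frac{c_H+O(1/|\omega|)}{|\omega|^{2\nu}} .
\end{equation}
Put $s_0:=S(0)$. For $L\ge10$ let $\T_L:=\R/L\Z$, and let $Y=(Y_1,\ldots,Y_n)$ consist of independent centered stationary Gaussian processes on $\T_L$ with covariance
$$
r_L(s):=\sum_{j\in\Z}r(s+jL)=\frac1L\sum_{\omega\in(2\pi/L)\Z}S(\omega)e^{i\omega s}.
$$
For $L=\infty$ we take $\T_\infty=\R$ and $Y(s)=e^{-Hs}B(e^s)$. We call a path \emph{ordered} if it takes values in the closure of $\W$. Using the closure changes our conditioning events only by null sets.

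Let $\HH$ be the reproducing kernel Hilbert space of $Y_1$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $\HH$ and of $\HH^n$. For finite $L$ we have $\langle1,f\rangle=s_0^{-1}\int f$. By \eqref{eq:S}, $\HH$ is the Sobolev space of order $\nu\in(1/2,3/2)$, uniformly in $L$.

For $0<\lambda\le1$ put $\|f\|_{(\lambda)}^2:=\|f\|^2+\lambda^{-2\nu}\|f\|_2^2$. Up to constants, $\lambda^H\|f\|_{(\lambda)}$ is the Sobolev norm of $f(\lambda\,\cdot)$. Let $(\eta_I)$ be a smooth partition of unity at scale $\lambda$, supported on equally spaced arcs $I$ of length $\lambda$ with bounded overlap. Then
\begin{gather}
\|f\|_\infty\le C\lambda^H\|f\|_{(\lambda)},\label{eq:emb}\\
\sum_I\|\eta_If\|^2_{(\lambda)}\le C\|f\|^2_{(\lambda)},\qquad \Big\|\sum_If_I\Big\|_{(\lambda)}^2\le C\sum_I\|f_I\|_{(\lambda)}^2,\label{eq:loc}
\end{gather}
whenever $f_I$ is supported in $I$. Here \eqref{eq:emb} is the Sobolev embedding, and \eqref{eq:loc} follows by interpolation between the orders $0$ and $2$. Let $\osc_\lambda f(s)$ be the uniform distance from $f$ to the affine functions on $[s-3\lambda,s+3\lambda]$. Then
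\begin{equation}\label{eq:osc}
\|\osc_\lambda f\|_2\le C\lambda^\nu\|f\|.
\end{equation}
Indeed, for the part of $f$ with frequencies above $1/\lambda$ this follows from \eqref{eq:emb} and \eqref{eq:loc}. For the remaining part $f_0$, Taylor's formula gives the bound $C\lambda^2\|f_0''\|_2\le C\lambda^\nu\|f\|$.

\paragraph*{Standard tools.} We use the following facts.
\begin{itemize}
\item[(G1)] A Gaussian measure conditioned on a convex set is log-concave. If $\phi\ge0$ is a concave function of a log-concave vector, then $t\mapsto\P(\phi\ge t)$ is log-concave, and hence $(\E\phi^p)^{1/p}\le C_p\E\phi$. A real log-concave variable exceeds its mean with probability at least $1/e$, and has exponential tails on the scale of its standard deviation. See \cite[Ch.~2]{bgvv}.
\item[(G2)] Under a Gaussian measure conditioned on a convex set, $\E e^{t(\Phi-\E\Phi)}\le e^{t^2/2}$ for every $\Phi$ that is $1$-Lipschitz with respect to the reproducing kernel norm \cite{bl}. Consequently, further conditioning on an event of probability $p$ changes $\E\Phi$ by at most $\sqrt{2\log(1/p)}$.
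\item[(G3)] If $G$ is a centered Gaussian process on an arc $J$ with $\E(G(s)-G(t))^2\le C|s-t|^{2H}$, then $\P(\sup_{s,t}|G(s)-G(t)|\le x)\ge\exp(-C'|J|x^{-1/H})$ for $x\le|J|^H$; see \cite[Sect.~3]{lishao}. By \v Sid\'ak's inequality the same bound holds for $\P(\sup_J|Y_1|\le x)$ when $x\le1\le|J|$.
\end{itemize}

\paragraph*{Proof of Proposition~\ref{prop:ex}.}
Let $\mu^f_{L,J}$ be the law of $Y+f$ conditioned to be ordered on $J$. We show that $\mu^0_{\infty,J}$, as $J\uparrow\R$, and $\mu^0_{L,\T_L}$, as $L\to\infty$, have \emph{the same limit}, and that means and covariances converge. This limit is stationary, and it defines $e^{-Hs}X(e^s)$. The absence of collisions will follow from \eqref{eq:room} below. In this proof the constants may depend on $n$. The coupling is in the spirit of \cite{fs}; a related weighted estimate for scalar FBM appears in \cite{hn}.

\medskip\noindent{\it Step 1: A weight.}
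Let $\varkappa=2\pi/L$ and $\varrho(s):=1+2\delta^2\varkappa^{-2}(1-\cos\varkappa s)$, with the obvious limits if $L=\infty$. Then
$$
\varrho(s+u)=\varrho(s)+\varrho'(s)\frac{\sin\varkappa u}{\varkappa}+\varrho''(s)\frac{1-\cos\varkappa u}{\varkappa^2}.
$$
The products of $r_L(u)$ with these two fractions have Fourier transforms bounded by $CS$, by \eqref{eq:S}. The functions $\varrho'/\varrho$ and $\varrho''/\varrho$ have $C^2$-norm $O(\delta)$, so multiplication by them has norm $O(\delta)$ on $\HH$. Hence, if $\Sigma$ is the covariance matrix of $Y$ on a finite set $\G$ and $\varrho$ acts diagonally, then $\varrho^{-1}\Sigma\varrho=\Sigma^{1/2}(I+E)\Sigma^{1/2}$ with $\|E\|_{\rm op}\le C\delta$. We fix $\delta$ with $C\delta\le1/3$. Then
\begin{equation}\label{eq:ct}
\varrho^{-1}\Sigma^{-1}\varrho=\Sigma^{-1/2}(I+E')\Sigma^{-1/2},\qquad\|E'\|_{\rm op}\le1/2 .
\end{equation}

\noindent{\it Step 2: Coupling.}
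The restriction of $\mu^f_{L,\G}$ to $\G$ is invariant for the diffusion with generator $\Delta-\Sigma^{-1}(z-f)\cdot\nabla$ and normal reflection in $\overline\W{}^{\G}$ \cite{tanaka}. Run the diffusions $z^f$ and $z^0$ in equilibrium with the same noise. The domain is a product of convex sets, so reflection does not increase any of the distances $|z^f(s)-z^0(s)|$, $s\in\G$. Put $u=(z^f-z^0)/\varrho$ and $|u|_\Sigma^2=u\cdot\Sigma^{-1}u$. By \eqref{eq:ct},
$$
\tfrac12\d|u|^2\le-u\cdot\varrho^{-1}\Sigma^{-1}\varrho\,(u-f/\varrho)\d t\le\big(-\tfrac14|u|_\Sigma^2+\tfrac94|f/\varrho|_\Sigma^2\big)\d t .
$$
Thus $\liminf_{t\to\infty}\E|u|_\Sigma^2\le9\|f/\varrho\|^2$, while $|u(s)|\le C|u|_\Sigma$. Let $F$ be a bounded Lipschitz function of the values at finitely many times in $J$. Letting $\G$ become dense in $J$, we obtain
\begin{equation}\label{eq:coup}
|\mu^f_{L,J}(F)-\mu^0_{L,J}(F)|\le C_F\|f/\varrho\|.
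\end{equation}

\noindent{\it Step 3: Conclusion.}
Let $M$ be large, $L>6M$ and $J\supset J_M:=[-2M,2M]$. On $[-L/2,L/2]$ take $f(s)=\chi(s/M)\varrho(s)^{1/2}(1,2,\ldots,n)$, where $\chi\ge0$ is smooth, vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Since $\varrho(s)\asymp1+s^2$, we have $\|f/\varrho\|\le CM^{-1/2}$.

The path $Y+f$ is ordered on $J_M$ with probability at least $e^{-CM}$, by (G3) and the Cameron--Martin formula. It fails to be ordered outside $J_M$ with probability at most $Ce^{-cM^2}$. So \eqref{eq:coup} gives
$$
|\mu^0_{L,J}(F)-\mu^f_{L,J_M}(F)|\le C_FM^{-1/2}.
$$
For fixed $M$, the term $\mu^f_{L,J_M}(F)$ converges to its counterpart on the line as $L\to\infty$. By the Cauchy criterion, the finite-dimensional laws of both families have a common limit.

By (G2), means and covariances converge and the centered processes are tight. On the line the means converge locally uniformly, since the mean at time $s$ for the window $J$ is the mean at time $0$ for the window $J-s$. This gives the weak convergence.

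\section{Mean gaps}\label{sec:gaps}

From now on $L<\infty$ and $n\ge4$. For use in Section~\ref{sec:crystal} we allow the top particle to be raised by $h\ge0$; the main case is $h=0$. Let $\e_1,\ldots,\e_n$ be the standard basis and $Z:=Y+h\e_n$. Let $\mu$ be $\P$ conditioned on $Z$ being ordered on $\T_L$. \emph{Expectations, variances and covariances now refer to $\mu$.} Define the gaps, means and pressures
$$
g_k:=Z_{k+1}-Z_k,\quad m_k:=\E Z_k(0),\quad a_k:=\E g_k(0),\quad p_k:=\frac1{s_0}\sum_{j>k}\E Y_j(0).
$$
We have $p_0=p_n=0$, because $\sum_jY_j$ is independent of the gaps. Put $n':=n$ if $h=0$ and $n':=n-1$ if $h>0$. The time scale of the $k$-th particle is $\tau_k:=\alpha_k^{1/H}\le1$. Note that
\begin{equation}\label{eq:scales}
\alpha_k^{-1/\theta}=\tau_k^{-1-H}=\hat k\Lambda_n,\qquad \gamma_k=\tau_k^{-2\nu},\qquad \max_k\alpha_k\to0\quad(n\to\infty).
\end{equation}

\begin{lem}\label{lem:gaps}
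For $1\le k<n'$ we have $a_k\le C\alpha_k$. If $h=0$, then $a_k\asymp\alpha_k$ and $\max_j|m_j|\le C\Lambda_n$.
\end{lem}

\noindent{\it Step 1: A large gap carries little pressure.}
For $x\in\R^{n-1}$ let $\ZZ(x):=\P(\min_{\T_L}g_k\ge x_k,\ \forall k)$. This function is log-concave. Shifting the particles $j>k$ by a constant and using the Cameron--Martin formula, we find $\partial_k\log\ZZ(0)=-Lp_k$. In particular $p_k\ge0$.

By stationarity, (G2) and Dudley's bound, $\E\sup_{s,t\in J}|g_k(s)-g_k(t)|\le C|J|^H$. Also $\mu(g_k(s)\ge a_k)\ge1/e$. Hence $\mu(\min_Jg_k\ge a_k/2)\ge1/4$ if $|J|\le ca_k^{1/H}$. The tail of $\min_Jg_k$ is log-concave by (G1), so $\mu(\min_Jg_k<x)\le3x/a_k$ for all $x>0$. A union bound gives, for every arc $J$,
\begin{equation}\label{eq:room}
\mu\big(\min_Jg_k<x\big)\le C\big(1+|J|a_k^{-1/H}\big)\,x/a_k .
\end{equation}
Taking $J=\T_L$ and $x\to0$ we get
\begin{equation}\label{eq:pup}
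p_k\le C\big(a_k^{-1}+a_k^{-1/\theta}\big).
\end{equation}

\noindent{\it Step 2: A small gap needs high pressure.}
Let $k<n'$ and $\bar p:=1+p_{k-1}+p_k+p_{k+1}$. We claim that
\begin{equation}\label{eq:plow}
a_k\ge c\,\bar p^{\,-\theta}.
\end{equation}
Under $\P$, the gap $g_k$ is centered and independent of the path obtained from $Z$ by replacing $Z_k$ and $Z_{k+1}$ by their average. Let $\ZZ'$ be the probability that this path is ordered.

Take $N$ equally spaced points $s_i$, with spacing $\lambda=L/N\le1$ and $\lambda\asymp\bar p^{\,-1/(1+H)}$. Under $\P$ the covariance matrix of $(g_k(s_i))$ is circulant, with eigenvalues at least $\lambda^{-1}\min_{|\omega|\le\pi/\lambda}S(\omega)\ge c\lambda^{2H}$. Markov's inequality under $\mu$, and then the volume of the $\ell^1$-ball, give
$$
\ZZ(0)\le2\ZZ'\,\P\Big(\sum_i|g_k(s_i)|\le2Na_k\Big)\le2\ZZ'(Ca_k\lambda^{-H})^N .
$$
Conversely, if the modified path is ordered and $|g_k|\le\lambda^H$, then the gaps $k-1,k,k+1$ of $Z$ are at least $-\lambda^H$ and the others are non-negative. By (G3) and the concavity of $\log\ZZ$,
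$$
\ZZ'e^{-CN}\le\ZZ(0)\exp(L\lambda^H\bar p)\le\ZZ(0)e^{CN}.
$$
Together these yield $a_k\ge c\lambda^H$, which is \eqref{eq:plow}.

\medskip\noindent{\it Step 3: Balance of forces.}
For $1\le k<n'$ we have $p_{k-1}-2p_k+p_{k+1}=-a_k/s_0$. Let $P:=\max_kp_k$. By \eqref{eq:plow}, $P\ge cn^2(1+P)^{-\theta}$, and so $P\ge cn\Lambda_n$. Since $p$ is concave and non-negative on $\{0,\ldots,n'\}$, we get $p_k\ge c\hat k\Lambda_n$ for $1\le k<n'$. Now \eqref{eq:pup} shows first that $a_k\le C$ and then, by \eqref{eq:scales}, that $a_k\le C\alpha_k$.

If $h=0$, then $\sum_jm_j=0$, so $|m_j|\le\sum_ka_k\le C\Lambda_n$. Hence $p_k\le C\hat k\Lambda_n$, and \eqref{eq:plow} gives $a_k\ge c\alpha_k$. The lemma is proved.

The lemma and \eqref{eq:room} are uniform in $L$, so they pass to the limit process. In particular, $X$ has no collisions.

\section{Lower bound}\label{sec:lower}

For $\varphi\in\HH^n$ and a continuous linear functional $\ell$ on $C(\T_L,\R^n)$, put
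$$
\EE(\varphi):=\|\varphi\|^2+\sum_{k<n}\gamma_k\|\varphi_{k+1}-\varphi_k\|_2^2,\qquad \EE^*(\ell):=\sup_{\varphi\ne0}\frac{\ell(\varphi)^2}{\EE(\varphi)} .
$$
In this section and the next we prove that, for $h=0$,
\begin{equation}\label{eq:main}
\Var\ell(Y)\asymp\EE^*(\ell).
\end{equation}
Both bounds use vector fields tangent to the constraints. For the lower bound we construct a field with mean $\varphi$ that changes a gap only where there is room. The idea of adapting a deformation to nearly saturated constraints is due to Richthammer \cite{richthammer}; see also \cite{mp}.

\medskip\noindent{\it Step 1: Discretization.}
This step applies to all $h\ge0$. Let $\G\subset\T_L$ be a dyadic grid, and let $V\subset\HH^n$ be spanned by the functions $r_L(\cdot-t)\e_j$ with $t\in\G$, $j\le n$. Let $\Pi f$ be the element of $V$ that agrees with $f$ on $\G$. On $\HH^n$ the map $\Pi$ is the orthogonal projection onto $V$. If $Z$ is conditioned to be ordered on $\G$ only, then $x:=\Pi Y$ has density $\rho(x)\propto e^{-\|x\|^2/2}$ on the polyhedron
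$$
K:=\{x\in V:\ x+h\e_n\mbox{ is ordered on }\G\}.
$$
As $\G$ is refined, $\Pi Y\to Y$ uniformly and in every $L^p$, and the conditioning events decrease to that of $\mu$. So we may work with $x$ and its gaps, provided that the constants do not depend on $\G$. We always take $\G$ fine enough in terms of $n,L,h$.

Fix a smooth $\eta:\R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. The bumps
$$
b_{s,\lambda}(t):=\lambda^H\eta((t-s)/\lambda),\qquad 0<\lambda\le1,
$$
satisfy $\|b_{s,\lambda}\|\le C$. In the rest of this section $h=0$.

\medskip\noindent{\it Step 2: A Cram\'er--Rao inequality.}
Let $w:K\to V$ be bounded and Lipschitz, with $x+\eps w(x)\in K$ for all $x\in K$ and all small $|\eps|$. Changing variables and using Jensen's inequality,
$$
\log\E e^{\eps(\ell-\E\ell)}\ge\E\Big[\eps^2\ell(w)-\eps\langle x,w\rangle-\frac{\eps^2}2\|w\|^2+\log\det(I+\eps Dw)\Big].
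$$
Adding the same inequality for $-\eps$ and letting $\eps\to0$ gives
\begin{equation}\label{eq:cr}
\Var\ell\ge2\E\ell(w)-\E\|w\|^2-\E\tr\big((Dw)^2\big).
\end{equation}

\noindent{\it Step 3: Three gaps rarely close together.}
For each $k<n$ choose a set $N_k=\{i_0,i_0+1,i_0+2\}\subset\{1,\ldots,n-1\}$ containing $k$, and a partition of unity $(\eta_I)$ at scale $\tau_k$. We call the pairs $\sigma=(k,I)$ cells. For a cell put
$$
u_i:=\min_{I\cap\G}g_i\quad(i\in N_k),\qquad u:=\sum_{i\in N_k}u_i .
$$
We claim that
\begin{equation}\label{eq:neg}
\E u^{-2}\le C\alpha_k^{-2}.
\end{equation}

Let $b=b_{s,\tau_k}$, where $s$ is the center of $I$, so that $b=\alpha_k$ on $I$. The vectors $v_i:=\Pi(b\,\e_{i_0+i})$, $i=1,2,3$, are orthogonal and have the same norm $\beta\le C$. Write $x=y+\sum z_iv_i$ with $y$ orthogonal to them. Let $t:=\beta^2|z|^2/2+t'$, where $t'$ is an independent standard exponential variable. The triple $(y,t,z)$ has density proportional to $e^{-\|y\|^2/2-t}$ on a convex set.

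Given $(y,t)$, the vector $z$ is therefore uniform on a convex subset of $\R^3$. Denote its volume by $\phi(y,t)^3$. By the Brunn--Minkowski inequality, $\phi$ is concave on $\{\phi>0\}$. For fixed $y$, the map $z\mapsto(u_i)_{i\in N_k}$ is affine with determinant $\alpha_k^3$. Hence the probability of $\{u\le\eps\alpha_k\}$ is at most $\eps^3\E\phi^{-3}$.

Let $Q$ be the log-concave probability measure with density proportional to $e^{-\|y\|^2/2-t}$ on $\{\phi>0\}$. The law of $(y,t)$ is $\phi^3\d Q/Q(\phi^3)$. By (G1), $\E\phi=Q(\phi^4)/Q(\phi^3)\le CQ(\phi^3)^{1/3}$. Thus
$$
\E\phi^{-3}=1/Q(\phi^3)\le C(\E\phi)^{-3},
$$
and \eqref{eq:neg} follows once we show $\E\phi\ge c$.

By \eqref{eq:room} and Lemma~\ref{lem:gaps}, with probability at least $0.9$ all gaps affected by the $v_i$ exceed $c\alpha_k$ on the support of $b$. The variables $\beta^2z_i=\langle x,v_i\rangle$ have bounded variance by (G2). As $\G$ is refined, their means tend to $s_0^{-1}m_{i_0+i}\int b=O(\Lambda_n\tau_k^{1+H})=O(1)$. So with probability at least $1/2$ the gaps have this much room, $|\beta^2z|\le C$, and $t'\ge c$. On that event the convex set contains a cube of fixed size around $z$. This proves \eqref{eq:neg}.

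\medskip\noindent{\it Step 4: The vector field.}
For a cell $\sigma=(k,I)$ let $\chi:=\min_{i\in N_k}u_i/u$. By \eqref{eq:room}, Lemma~\ref{lem:gaps} and Markov's inequality, $\E\chi\ge c$. Define
$$
\pi_i^\sigma:=\frac{u_i}u+\Big(\delta_{ik}-\E\frac{u_i}u\Big)\frac{\chi}{\E\chi},\qquad i\in N_k .
$$
Then $\sum_i\pi^\sigma_i=1$, $\E\pi_i^\sigma=\delta_{ik}$ and $|\pi_i^\sigma|\le Cu_i/u$. The derivative of $\pi_i^\sigma$ in a direction $v$ is bounded by $Cu^{-1}\max_{|j-k|\le3}\max_{I\cap\G}|v_j|$.

Given $\varphi\in\HH^n$, put $\psi_\sigma:=\eta_I(\varphi_{k+1}-\varphi_k)$. By \eqref{eq:loc} and \eqref{eq:scales}, $\sum_\sigma\|\psi_\sigma\|_{(\tau_k)}^2\le C\EE(\varphi)$. Set
\begin{equation}\label{eq:w}
w_j:=\varphi_1+\sum_\sigma\psi_\sigma\sum_{i\in N_k,\,i<j}\pi_i^\sigma=\varphi_j+\sum_\sigma\psi_\sigma\vartheta_j^\sigma,
\end{equation}
where $\vartheta_j^\sigma:=\sum_{i\in N_k,\,i<j}(\pi_i^\sigma-\delta_{ik})$. The variables $\vartheta^\sigma_j$ are bounded and centered, and vanish unless $j\in\{i_0+1,i_0+2\}$. Hence $\E w=\varphi$ and, by \eqref{eq:loc}, $\|w\|^2\le C\EE(\varphi)$. Moreover,
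$$
\tr\big((D\Pi w)^2\big)=\sum_{\sigma,j,\sigma',j'}D\vartheta_j^\sigma[\Pi(\psi_{\sigma'}\e_{j'})]\;D\vartheta_{j'}^{\sigma'}[\Pi(\psi_\sigma\e_j)].
$$
A term vanishes unless $|k-k'|\le5$ and $I\cap I'\ne\emptyset$. So each cell occurs in a bounded number of terms, and \eqref{eq:neg} and \eqref{eq:emb} give
$$
\E\big|\tr\big((D\Pi w)^2\big)\big|\le C\sum_\sigma\alpha_k^{-2}\|\psi_\sigma\|_\infty^2\le C\EE(\varphi).
$$

To apply \eqref{eq:cr}, multiply each $\pi_i^\sigma$ in the first expression in \eqref{eq:w} by $u/(u+\delta)$. The resulting field $w^\delta$ is bounded and Lipschitz, and $|w^\delta_{i+1}-w^\delta_i|\le C'g_i$ on $\G$ for some finite $C'$. Thus $\Pi w^\delta$ is admissible in Step~2. By \eqref{eq:neg} and dominated convergence we may let $\delta\to0$, which gives
$$
\Var\ell\ge2\ell(\Pi\varphi)-C\EE(\varphi).
$$
Refining $\G$ and optimizing over $\varphi$ proves the lower bound in \eqref{eq:main}.

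\section{Upper bound}\label{sec:upper}

We keep the discretization and allow any $h\ge0$. We represent covariances by a vector field, in the manner of Helffer and Sj\"ostrand \cite{hs}. The constraints add no curvature inside $K$, so their stiffness has to be recovered from the boundary condition.

\medskip\noindent{\it Step 1: A Neumann problem.}
Equip $\HH^n$ with the norm $(\sum_j\|f_j\|_{(\tau_j)}^2)^{1/2}$, and let $|\cdot|_*$ be the quotient norm induced on $V$ by $\Pi$. By \eqref{eq:emb},
\begin{equation}\label{eq:point}
|v_j(t)|\le C\alpha_j|v|_*,\qquad v\in V,\ t\in\G .
\end{equation}
Gradients and Hilbert--Schmidt norms are taken with respect to these norms. We claim that there is a field $w\in W^{1,2}(K,\rho;V)$, with trace tangent to the facets of $K$, such that for all Lipschitz $\Phi$
\begin{equation}\label{eq:reilly}
\Cov(\Phi,\ell)=\E D\Phi[w],\qquad \E\|w\|^2+\E\|Dw\|_{\rm HS}^2\le\Var\ell .
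\end{equation}

Suppose first that $K$ is replaced by a smooth bounded convex domain. Take $w=\nabla U$, where $-{\rm div}(\rho\nabla U)=\rho\,(\ell-\E\ell)$ with the Neumann condition. Integration by parts gives the first relation. The weighted Reilly formula \cite[Theorem~1.1]{km} states that
$$
\Var\ell=\E\|Dw\|_{\rm HS}^2+\E D^2(-\log\rho)[w,w]+\int_{\partial K}{\rm II}(w,w)\,\rho .
$$
The middle term equals $\E\|w\|^2$, and the second fundamental form ${\rm II}$ is non-negative.

Now approximate $K$ by such domains, containing its intersections with growing balls, and take a weak limit in $W^{1,2}$ on bounded parts of $K$. Both relations survive. The first one, applied to compactly supported $\Phi$, shows by the divergence theorem that the normal trace of $w$ vanishes.

Let $T_j(x)$ be the operator $f\mapsto Dw(x)[\Pi(f\e_j)]$ from $(\HH,\|\cdot\|_{(\tau_j)})$ to $V$, and put $M_j^2:=\E\|w_j\|^2+\E\|T_j\|_{\rm HS}^2$. Since $\Pi$ is a contraction, $\sum_jM_j^2\le\Var\ell$.

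\medskip\noindent{\it Step 2: Moving to a collision.}
Fix $k<n'$ and write $\tau=\tau_k$ and $f=w_{k+1}-w_k$. The means $\E x_k\le\E x_{k+1}$ are constant on $\G$. We assume $\E x_{k+1}\ge0$ there, and push particle $k+1$ down. Otherwise $\E x_k\le0$, and the same argument applies with particle $k$ pushed up.

Let $\tau\le\lambda\le1$, $s\in\T_L$ and $v:=\Pi(b_{s,\lambda}\e_{k+1})$. Along the ray $x-zv$, $z\ge0$, only the $k$-th gap decreases on $\G$. The ray leaves $K$ at some $z=z^*(x)$, through a facet $\{g_k(t^*)=0\}$ with $|t^*-s|\le\lambda$. If $s'$ is the grid point nearest to $s$, then $z^*\le(\tau/\lambda)^Hg_k(s')/\alpha_k$. Consider the event
$$
A(s,\lambda):=\{z^*\,(1+\langle x,v\rangle_-)\le1\}.
$$
The function $\E x_{k+1}$ is a non-negative multiple of $\sum_{t\in\G}r_L(\cdot-t)$, so $\E\langle x,v\rangle\ge0$. By (G2), the negative part $\langle x,v\rangle_-$ has bounded moments of every order. So does $g_k(s')/\alpha_k$, by (G1) and Lemma~\ref{lem:gaps}. Therefore
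\begin{equation}\label{eq:bad}
\E{\bf1}_{A(s,\lambda)^c}\le C(\tau/\lambda)^6 .
\end{equation}

For almost every $x$, the field $w$ is absolutely continuous along the ray, and $f(t^*)=0$ at the exit point by tangency. Using \eqref{eq:point}, we get at the point $x$
$$
U(s,\lambda):=\min_{|t-s|\le\lambda}|f(t)|\le C\alpha_k\int_0^{z^*}|T_{k+1}(x-zv)\,b_{s,\lambda}|_*\d z .
$$
On $A(s,\lambda)$ we have $z^*\le1$ and, for $0\le z\le z^*$,
$$
\rho(x-zv)/\rho(x)=\exp\big(z\langle x,v\rangle-z^2\|v\|^2/2\big)\ge c .
$$
By the Cauchy--Schwarz inequality and a change of variables,
$$
\E{\bf1}_{A(s,\lambda)}U(s,\lambda)^2\le C\alpha_k^2\,\E|T_{k+1}b_{s,\lambda}|_*^2 .
$$
The operator $\int b_{s,\lambda}\otimes b_{s,\lambda}\d s$ on $(\HH,\|\cdot\|_{(\tau_{k+1})})$ is the Fourier multiplier
$$
\big(S(\omega)^{-1}+\tau_{k+1}^{-2\nu}\big)\lambda^{2H+2}|\hat\eta(\lambda\omega)|^2\le C\tau(\lambda/\tau)^4 .
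$$
Since $\alpha_k^2\tau=\tau^{2\nu}$, integration over $s$ yields
\begin{equation}\label{eq:U}
\int\E{\bf1}_{A(s,\lambda)}U(s,\lambda)^2\d s\le C\tau^{2\nu}(\lambda/\tau)^4M_{k+1}^2 .
\end{equation}

\noindent{\it Step 3: Summation over scales.}
Comparing $f$ with an affine function, we see that
$$
|f(s)|\le U(s-2\lambda,\lambda)+U(s+2\lambda,\lambda)+2\osc_\lambda f(s).
$$
Let $\lambda_i=2^i\tau$ for $0\le i\le i_*$, where $\lambda_{i_*}\in(1/2,1]$. For $0\le i<i_*$ put $A_i(s):=A(s-2\lambda_i,\lambda_i)\cap A(s+2\lambda_i,\lambda_i)$. Let $A_{i_*}(s):=K$ and $A_{-1}(s):=\emptyset$. Then
$$
\int\E{\bf1}_{A_i(s)}f(s)^2\d s\le C\tau^{2\nu}2^{4i}(M_k^2+M_{k+1}^2).
$$
For $i<i_*$ this follows from \eqref{eq:U} and \eqref{eq:osc}, and for $i=i_*$ from $\|f\|_2\le C\|f\|$. Consider the first $i$ for which $A_i(s)$ occurs. By \eqref{eq:bad},
$$
\E|f(s)|\le\sum_i\E{\bf1}_{A_{i-1}(s)^c}{\bf1}_{A_i(s)}|f(s)|\le C\sum_i2^{-3i}\big(\E{\bf1}_{A_i(s)}f(s)^2\big)^{1/2}.
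$$
We take $L^2$-norms in $s$ and sum over $k$. The result is
\begin{equation}\label{eq:key}
\sum_{k<n'}\gamma_k\int\big(\E|w_{k+1}(s)-w_k(s)|\big)^2\d s\le C\Var\ell .
\end{equation}

For $h=0$, \eqref{eq:reilly} and \eqref{eq:key} give $\EE(\E w)\le C\Var\ell$. Hence
$$
\Var\ell=\ell(\E w)\le\big(C\EE^*(\ell)\Var\ell\big)^{1/2}.
$$
Refining $\G$ completes the proof of \eqref{eq:main}.

We record a second consequence, valid under $\mu$ for all $h\ge0$. If $F$ is a $1$-Lipschitz function of the gaps with indices in $D\subset\{1,\ldots,n'-1\}$, then \eqref{eq:reilly} and \eqref{eq:key} give
\begin{equation}\label{eq:resp}
\int\Cov\big(F(g(s)),\ell\big)^2\d s\le C\Var\ell\,\sum_{k\in D}\gamma_k^{-1}.
\end{equation}

\noindent{\it Step 4: Proof of Theorem~\ref{thm:cov}.}
Put $G_z(y):=y\cdot(z+\LL_n)^{-1}y$. For $\ell(\varphi)=y\cdot\varphi(0)$, Fourier expansion gives $\EE^*(\ell)=L^{-1}\sum_\omega G_{1/S(\omega)}(y)$. Letting $L\to\infty$ in \eqref{eq:main} and using the spectral theorem, we obtain
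\begin{equation}\label{eq:int}
\Var\sum_ky_kX_k\asymp\int_0^\infty G_{1+\omega^{2\nu}}(y)\d\omega=C\,y\cdot(I+\LL_n)^{-1+1/(2\nu)}y .
\end{equation}
This is the first assertion.

Now let either $y=\e_k$ and $j=\hat k$, or $y=\e_{k+j}-\e_k$ and $1\le j\le\hat k/2$. We claim that for $z\ge1$
\begin{equation}\label{eq:res}
G_z(y)\asymp\big(\gamma_k/j+\sqrt{z\gamma_k}+z\big)^{-1}.
\end{equation}
Recall that $G_z(y)=\sup_f(y\cdot f)^2/Q_z(f)$, where $Q_z(f)=f\cdot(z+\LL_n)f$. For the lower bound take $f_i=(1-|i-k|/l)_+$ with $l=\max(1,\min(j/2,\sqrt{\gamma_k/z}))$.

For the upper bound, we have $f_k^2\le Q_z(f)/z$. Averaging over $l\le\hat k/2$ neighbouring sites gives $f_k^2\le C((zl)^{-1}+l/\gamma_k)Q_z(f)$. The same bounds at $k+j$ handle the case of a difference. This settles $z\ge\gamma_k/j^2$. For smaller $z$ we need $G_z(y)\le Cj/\gamma_k$. For a difference this is the Cauchy--Schwarz inequality. For $y=\e_k$, choose $i\in[n/4,3n/4]$ with $f_i^2\le CQ_z(f)/n$. The sum of $1/\gamma_{i'}$ between $k$ and $i$ is at most $C\hat k/\gamma_k$, and $1/n\le\hat k/\gamma_k$. This proves \eqref{eq:res}.

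Insert \eqref{eq:res} into \eqref{eq:int} and substitute $\omega=u/\tau_k$. Since $\gamma_k\ge j^2$ and $1/(\gamma_k\tau_k)=\alpha_k^2$, the variance is of order
$$
\alpha_k^2\int_0^\infty\frac{\d u}{1/j+u^\nu+u^{2\nu}}\asymp\alpha_k^2\,v_H(j).
$$

\section{Limit shape}\label{sec:shape}

Here $h=0$. We fix a Banach limit $\LIM$ as $L\to\infty$ that is invariant under dilations of $L$. It is linear and positive, and it extends the usual limit.

We also use the following observation. Let $\Psi(f)$ be the probability that a stationary Gaussian process on $\T_L$, together with a given continuous function $f$, satisfies a fixed closed convex constraint at all times. Then $\Psi$ is log-concave, rotation invariant and upper semicontinuous. Hence
\begin{equation}\label{eq:jensen}
\Psi(f)\le\Psi(\bar f),\qquad\bar f:=L^{-1}\textstyle\int f .
\end{equation}

\noindent{\it Step 1: A small deviation constant.}
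For a spectral density $T$, let $Y^T$ consist of $d$ independent centered Gaussian processes with covariance $L^{-1}\sum_{\omega\ne0}T(\omega)e^{i\omega s}$. Let $\Delta_d:=\{0\le x_1\le\cdots\le x_d\le1\}$ and
$$
\beta_d(T,w):=\LIM\Big[-\frac1L\log\sup_{z\in\R^d}\P\big(z+Y^T(s)\in w\Delta_d,\ \forall s\in\T_L\big)\Big].
$$
We use $S$, $S_0:=c_H|\omega|^{-1-2H}$, $S_1:=C|\omega|^{-1-2H'}$ with $H'=(1+H)/2$, and their sums. For these, the expression in brackets is bounded for large $L$, by (G3).

By \eqref{eq:jensen}, $\beta_d$ is increasing in $T$. By independence and convexity, $\beta_d(T+T',w+w')\le\beta_d(T,w)+\beta_d(T',w')$. Scaling gives $\beta_d(S_0,w)=\kappa_dw^{-1/H}$ for some $\kappa_d\ge0$, and $\beta_d(S_1,w)=\beta_d(S_1,1)w^{-1/H'}$. By \eqref{eq:S} we may assume $|S-S_0|\le S_1$. Splitting $w$ into $(1-\eps)w$ and $\eps w$, we conclude that
\begin{equation}\label{eq:kappa}
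\lim_{w\to0}w^{1/H}\beta_d(S,w)=\kappa_d .
\end{equation}
Stacking intervals of lengths $d$ and $d'$ shows that $\kappa_dd^{-1/H}$ is subadditive in $d$. So $\kappa:=\lim_d\kappa_dd^{-1-1/H}\in[0,\infty)$ exists.

Let ${\mathcal Q}$ be the class of absolutely continuous $q$ on $[0,1]$ for which $q'(y)\min(y,1-y)^{\theta}$ is bounded above and below by positive constants. For $q\in{\mathcal Q}$ put
$$
{\mathcal I}(q):=\int_0^1\Big(\frac{q(y)^2}{2s_0}+\kappa\,q'(y)^{-1/H}\Big)\d y .
$$
In the rest of this section $m_k=\E X_k$. By Lemma~\ref{lem:gaps}, the polygonal interpolations of $k/n\mapsto m_k/\Lambda_n$ are relatively compact in $C[0,1]$, and their limit points belong to ${\mathcal Q}$. Fix a subsequence with limit $q$, and let $F_n:=\LIM[-L^{-1}\log\ZZ(0)]$.

\medskip\noindent{\it Step 2: Lower bound for $F_n$.}
Under $\P$, the time average $\bar Y$ has covariance $(s_0/L)I$ and is independent of $Y-\bar Y$. By (G2), $\mu(|\bar Y-m|\le n^{-2})\to1$ as $L\to\infty$. So for large $L$,
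$$
\ZZ(0)\le2\,\P(|\bar Y-m|\le n^{-2})\sup_{|z-m|\le n^{-2}}\P(z+Y-\bar Y\mbox{ is ordered}).
$$
Condition on the particles with indices $k_i=i(d+1)$. The blocks between them become independent. By \eqref{eq:jensen}, the probability for each block can only increase if its two neighbours are replaced by their time averages. Therefore
$$
F_n\ge\frac{(|m|-n^{-2})^2}{2s_0}+\sum_i\beta_d\big(S,\,m_{k_{i+1}}-m_{k_i}+2n^{-2}\big).
$$
For fixed $d$ the widths tend to zero uniformly, and the term $2n^{-2}$ is negligible in them. We apply \eqref{eq:kappa}, the identity $(n/\Lambda_n)^{1/H}=\Lambda_n^2$, and the lower semicontinuity of the convex functional $\int(q')^{-1/H}$. Letting $n\to\infty$ along the subsequence and then $d\to\infty$, we get
$$
\liminf F_n/(n\Lambda_n^2)\ge{\mathcal I}(q).
$$

\noindent{\it Step 3: Upper bound for $F_n$.}
Let $\tilde q\in{\mathcal Q}$, $N=\lceil n/d\rceil$, $y_i=\Lambda_n\tilde q(i/N)$ and $w_i=y_{i+1}-y_i$. Then $\ZZ(0)$ is at least the product over $i$ of the probabilities that $d$ particles stay ordered in $[y_i,y_{i+1}]$.

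For one such block it suffices that $z+Y-\bar Y$ stays in $(y_i,\ldots,y_i)+(1-\eps)w_i\Delta_d$ and that $\bar Y\in z+\eps w_i\Delta_d$. Choose $z$ nearly optimal for the first event. Since $Y-\bar Y$ has zero average, $z+\eps w_i\Delta_d\subset[y_i,y_{i+1}]^d$. Hence
$$
F_n\le\sum_i\Big(\frac{d\max(y_i^2,y_{i+1}^2)}{2s_0}+\beta_d(S,(1-\eps)w_i)\Big).
$$
Again $\max_iw_i\to0$. We use \eqref{eq:kappa} and Jensen's inequality, and let $n\to\infty$, $d\to\infty$ and $\eps\to0$. This gives $\limsup F_n/(n\Lambda_n^2)\le{\mathcal I}(\tilde q)$.

\medskip\noindent{\it Step 4: The variational problem.}
We have shown that $q$ minimizes ${\mathcal I}$ over ${\mathcal Q}$. In particular $\kappa>0$, since otherwise $q/2$ would do better. In terms of the density $\rho$ with quantile function $q$,
$$
{\mathcal I}(q)=\int\Big(\frac{x^2}{2s_0}\rho(x)+\kappa\rho(x)^{1+1/H}\Big)\d x .
$$
This strictly convex functional has the unique minimizer
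\begin{equation}\label{eq:tf}
\rho(x)=\Big(\frac{\theta\,(R^2-x^2)_+}{2s_0\kappa}\Big)^H
\end{equation}
among probability densities, with $R$ fixed by normalization. Its quantile function $q_H$ belongs to ${\mathcal Q}$, so $q=q_H$. Finally, $\E\max_k|X_k-m_k|\le C\sqrt{\log n}$ by (G2), and Theorem~\ref{thm:shape} follows.

\section{Crystallization}\label{sec:crystal}

Theorem~\ref{thm:cov} confines the particles near their means when $H<1/2$. It remains to see that the configuration is periodic. We do this by removing an extreme particle.

\medskip\noindent{\it Step 1: Raising the top particle.}
Let $F$ be a $1$-Lipschitz function of a fixed number of consecutive gaps with indices in $[\delta n,(1-\delta)n]$. Constants may now depend on this number and on $\delta$. Write $\Phi(h):=\E F(g(0))$ and $m_n(h)$ for the expectations in the model of Section~\ref{sec:gaps}, and let $\ell:=s_0^{-1}\int Y_n$. By the Cameron--Martin formula and stationarity,
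$$
\Phi'(h)=\Cov(F(g(s)),\ell)\ \mbox{ for all }s,\qquad \Var\ell=L\,m_n'(h)/s_0 .
$$
In the bulk $\gamma_k\ge cn^2$, so \eqref{eq:resp} gives $\Phi'(h)^2\le Cn^{-2}m_n'(h)$. Hence
\begin{equation}\label{eq:raise}
|\Phi(h)-\Phi(0)|\le\frac Cn\sqrt{h\,(m_n(h)-m_n(0))}.
\end{equation}

\noindent{\it Step 2: Detaching it.}
Let $Q$ be the law under which only the first $n-1$ particles are conditioned to be ordered. Let $m^*$ be the $Q$-mean of $Z_{n-1}(0)$, and take $h=m^*+10\log n$. Then $\mu=Q(\,\cdot\mid A)$ with $A:=\{Y_n+h\ge Z_{n-1}\mbox{ on }\T_L\}$.

Divide $\T_L$ into $\lceil L\rceil$ equal arcs $I$. Since $r_L\ge0$, Slepian's inequality gives
$$
Q(A\mid Z_{n-1})\ge\prod_I\Psi\big(\max_IZ_{n-1}-h\big),\qquad\Psi(u):=\P\big(\min_IY_n\ge u\big).
$$
We have $-\log\Psi(u)\le Ce^u$ for all $u$. For $u\le0$ this follows from the Gaussian tail of the minimum, and for $u>0$ from (G3) and a Cameron--Martin shift. By Jensen's inequality, (G2) and Dudley's bound,
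$$
-\log Q(A)\le CLe^{m^*-h}=CLn^{-10}.
$$
The time averages of $F(g(s))$ and of $Z_n(s)$ are $CL^{-1/2}$-Lipschitz for $\|\cdot\|$. By (G2) and stationarity, $\Phi(h)=Q(F(g(0)))+O(n^{-5})$ and $m_n(h)=h+O(n^{-5})$.

Now let $L\to\infty$. Theorem~\ref{thm:shape}, applied for $n$ and $n-1$, shows that $h=O(\Lambda_n)$ and $h-m_n(0)=o(\Lambda_n)$. By \eqref{eq:raise}, the expectations of $F$ in the systems of $n$ and of $n-1$ particles differ by $o(\Lambda_n/n)$, uniformly in $F$.

By symmetry we may remove the bottom particle instead, which shifts all indices by one. Comparing the two results, we find that in the $n$-particle system
\begin{equation}\label{eq:shift}
\E F(g_{i+1},\ldots,g_{i+d})-\E F(g_{i},\ldots,g_{i+d-1})=o(\Lambda_n/n)
\end{equation}
for fixed $d$, uniformly over $i$ in the bulk and over $1$-Lipschitz $F$. Here $g_i=X_{i+1}-X_i$.

\medskip\noindent{\it Step 3: Proof of Theorem~\ref{thm:crystal}.}
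In the bulk the mean gap is of order $\Lambda_n/n$. So \eqref{eq:shift} implies that $\E\xi_j^{(n)}\to j$, and that every limit of the increment sequence $(\xi^{(n)}_{j+1}-\xi^{(n)}_j)_j$ is stationary.

Let $H<1/2$. By Theorem~\ref{thm:cov} and (G1), the centered variables $\xi^{(n)}_j-\E\xi^{(n)}_j$ with $|j|\le\hat k/2$ have uniformly exponential tails. This gives tightness and the form $j+\zeta_j$ of every limit, with $\zeta_j$ centered and with the same tails.

For $y=N^{-1}\sum_{j=1}^N\e_{k+j}$ and $N\le\hat k/2$, \eqref{eq:res} and convexity give $G_z(y)\le C(z\gamma_k)^{-1/2}$. Also $G_z(y)\le1/(Nz)$. By \eqref{eq:int},
$$
\E\Big(\frac1N\sum_{j=1}^N\zeta_j\Big)^2\le C\int_0^\infty\min\big(u^{-\nu},N^{-1}u^{-2\nu}\big)\d u\le CN^{1-1/\nu},
$$
which tends to zero because $\nu<1$. Hence $\zeta_i=\lim_NN^{-1}\sum_{j=1}^N(\zeta_i-\zeta_{i+j})$ in $L^2$. The increments are stationary, so $(\zeta_j)$ is stationary. Thus the law of $\Xi$ is invariant under integer shifts.

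By the Borel--Cantelli lemma, almost surely $2^{-i}\sum_{j=1}^{2^i}\zeta_j\to0$ and $\zeta_j=O(\log|j|)$. Let $x_1\le x_2\le\cdots$ be the positive points of $\Xi+x$. Then $x_j=x+j+J+\zeta_{j+J}$ for a random integer $J$, so
$$
\lim_{i\to\infty}2^{-i}\sum_{j=1}^{2^i}(x_j-j)\equiv x\pmod1\quad\mbox{almost surely}.
$$
The unlabelled configuration therefore determines $x$ modulo $1$, which proves the singularity.

The numbers of points of $\Xi$ and of $\Z$ in $[x,y]$ differ by at most $\sum_j{\bf1}\{|\zeta_j|\ge\min(|j-x|,|j-y|)\}$. This sum is bounded in $L^2$ by the exponential tails. Part (a) is proved.

Let $H>1/2$. The conditioning involves only the gaps. So $n^{-1}\sum_jX_j$ is Gaussian with variance $1/n$ and independent of them. Shifting all particles by $x\,\E(X_{k+1}-X_k)$ thus changes their law by at most $C|x|\Lambda_n/\sqrt n\to0$ in total variation. The variance estimate in (b) follows from Theorem~\ref{thm:cov} and Lemma~\ref{lem:gaps}.

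\section{Generalizations and open questions}\label{sec:open}

\paragraph*{Several times.}
Relation \eqref{eq:main} holds for all linear functionals. Hence every finite linear combination of the variables $e^{-Hs}X_k(e^s)$ has, up to constants depending only on $H$, the same variance as for the stationary Gaussian process with spectral matrix $(1+|\omega|^{2H+1}+\LL_n)^{-1}$.

\paragraph*{Other cones.}
The convergence in Proposition~\ref{prop:ex} holds for every non-empty open convex cone. One only replaces $(1,\ldots,n)$ in Step~3 of its proof by a vector of the cone. We have not computed the exit exponent of a circular cone, which is asked for in \cite{al}.

\paragraph*{Limit laws.}
Theorem~\ref{thm:crystal} describes all limit points, but we have not shown that there is only one. We expect this for every $H$, which would give a fractional analogue of the sine process. By Theorem~\ref{thm:cov} and log-concavity, $(X_n-\E X_n)/\alpha_n$ is tight and has only non-degenerate limit points. It would be interesting to prove convergence and to describe the resulting analogue of the Tracy--Widom law.

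\paragraph*{The radius.}
Formula \eqref{eq:tf} expresses $R_H$ through the small deviation constant $\kappa$. In particular, $\kappa$ does not depend on the choice of $\LIM$. For $H=1/2$ one has $s_0=4$, $\kappa=\pi^2/6$ and $R=2$. We do not know $\kappa$ for any other $H$.

\begin{thebibliography}{99}\small
\bibitem{agp} A. Adhikari, R. Gheissari, R. Peled. On the rigidity of sloped height functions in $d\ge3$ and non-crossing surfaces. arXiv:2609.01499.
\bibitem{agl} M. Aizenman, S. Goldstein, J. L. Lebowitz. Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems. J. Stat. Phys. 103 (2001).
\bibitem{agz} G. W. Anderson, A. Guionnet, O. Zeitouni. {\it An Introduction to Random Matrices.} Cambridge Univ. Press, 2010.
\bibitem{al} F. Aurzada, M. Lifshits. The first exit time of fractional Brownian motion from a parabolic domain. Theory Probab. Appl. 64 (2019).
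\bibitem{bs} R. Ba\~nuelos, R. G. Smits. Brownian motion in cones. Probab. Theory Related Fields 108 (1997).
\bibitem{bl} S. G. Bobkov, M. Ledoux. From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities. Geom. Funct. Anal. 10 (2000).
\bibitem{bgvv} S. Brazitikos, A. Giannopoulos, P. Valettas, B.-H. Vritsiou. {\it Geometry of Isotropic Convex Bodies.} Amer. Math. Soc., 2014.
\bibitem{dallaporta} S. Dallaporta. Eigenvalue variance bounds for Wigner and covariance random matrices. Random Matrices Theory Appl. 1 (2012).
\bibitem{deblassie} R. D. DeBlassie. Exit times from cones in $\R^n$ of Brownian motion. Probab. Theory Related Fields 74 (1987).
\bibitem{fisher} M. E. Fisher. Walks, walls, wetting, and melting. J. Stat. Phys. 34 (1984).
\bibitem{fs} T. Funaki, H. Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. Comm. Math. Phys. 185 (1997).
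\bibitem{grabiner} D. J. Grabiner. Brownian motion in a Weyl chamber, non-colliding particles, and random matrices. Ann. Inst. H. Poincar\'e Probab. Statist. 35 (1999).
\bibitem{gustavsson} J. Gustavsson. Gaussian fluctuations of eigenvalues in the GUE. Ann. Inst. H. Poincar\'e Probab. Statist. 41 (2005).
\bibitem{hn} E. Hashorva, S. Novikov. Sharp persistence asymptotics for fractional Brownian motion. arXiv:2612.33510.
\bibitem{hs} B. Helffer, J. Sj\"ostrand. On the correlation for Kac-like models in the convex case. J. Stat. Phys. 74 (1994).
\bibitem{helfrich} W. Helfrich. Steric interaction of fluid membranes in multilayer systems. Z. Naturforsch. A 33 (1978).
\bibitem{jj} S. Jansen, P. Jung. Wigner crystallization in the quantum 1D jellium at all densities. Comm. Math. Phys. 331 (2014).
\bibitem{km} A. V. Kolesnikov, E. Milman. Brascamp--Lieb-type inequalities on weighted Riemannian manifolds with boundary. J. Geom. Anal. 27 (2017).
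\bibitem{kunz} H. Kunz. The one-dimensional classical electron gas. Ann. Physics 85 (1974).
\bibitem{lishao} W. V. Li, Q.-M. Shao. Gaussian processes: inequalities, small ball probabilities and applications. {\it Handbook of Statistics} 19, North-Holland, 2001.
\bibitem{mp} P. Mi{\l}o\'s, R. Peled. Delocalization of two-dimensional random surfaces with hard-core constraints. Comm. Math. Phys. 340 (2015).
\bibitem{molchan} G. M. Molchan. Maximum of a fractional Brownian motion: probabilities of small values. Comm. Math. Phys. 205 (1999).
\bibitem{moench} C. M\"onch. Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion. arXiv:2607.21374.
\bibitem{npa} D. Nualart, V. P\'erez-Abreu. On the eigenvalue process of a matrix fractional Brownian motion. Stochastic Process. Appl. 124 (2014).
\bibitem{pei} Y. R. Pei. Uniform displacement bounds and Gibbs limits for periodic one-dimensional Riesz gases. arXiv:2609.28503.
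\bibitem{richthammer} T. Richthammer. Translation-invariance of two-dimensional Gibbsian point processes. Comm. Math. Phys. 274 (2007).
\bibitem{spitzer} F. Spitzer. Some theorems concerning 2-dimensional Brownian motion. Trans. Amer. Math. Soc. 87 (1958).
\bibitem{tanaka} H. Tanaka. Stochastic differential equations with reflecting boundary condition in convex regions. Hiroshima Math. J. 9 (1979).
\bibitem{wla} M. Weber, D. J. Luitz, F. F. Assaad. Dissipation-induced order: the $S=1/2$ quantum spin chain coupled to an Ohmic bath. arXiv:2112.02124.
\end{thebibliography}

\end{document}
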